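# STARK OPERATORS WITH ROUGH POTENTIALS: PURELY ABSOLUTELY CONTINUOUS SPECTRUM FOR ALMOST EVERY FIELD

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the one-dimensional operators
$$H_F=-\frac{d^2}{dx^2}-Fx+V(x),\qquad F>0,$$
where $V$ is a fixed real function or distribution. We prove that for almost every $F$ the spectrum is purely absolutely continuous and every state is uniformly accelerated. The hypothesis on $V$ is a weighted $L_2$ condition, optimal in the power scale, that requires neither smoothness nor decay. It admits every bounded measurable potential and every periodic potential in $H^{-1/2}$. In particular, Ao's conjecture on periodic potentials with shrinking gaps holds for almost every field.

## 1. Introduction

The subject of this paper is the operator in $L_2(\mathbb R)$
$$H_F=-\frac{d^2}{dx^2}-Fx+V(x),\qquad F>0,\tag{1.1}$$
with real $V$. For $V=0$ the spectrum is purely absolutely continuous (a.c.) and fills $\mathbb R$, and the field accelerates every state. We ask how rough $V$ can be before this picture breaks down.

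When $F$ is prescribed, little roughness is allowed. The spectrum stays purely a.c. if $V'$ and $V''$ are bounded [2], but potentials decaying almost as fast as $|x|^{-1/2}$ can produce dense point spectrum [15]. Christ and Kiselev [6] proved that the a.c. part survives if $V=O(|x|^{-1/4-\epsilon})$ or $V\in C^{1/2+\epsilon}$. They also constructed $V\in C^{1/2}$ with $V=O(|x|^{-1/4})$ for which the spectrum is purely singular.

For periodic $V$, Ao [1] predicted that the spectral type is governed by the gaps of $-d^2/dx^2+V$. If the $n$-th gap has length of order $n^{-\alpha}$, the spectrum should be continuous for $\alpha>0$, and pure point for $\alpha<0$ at non-resonant fields. The borderline $\alpha=0$ is the $\delta$-comb, treated for $F\in\pi^2\mathbb Q$ in [4, 12]. Purely a.c. spectrum is known for $V\in H^s(\mathbb T)$, $s>0$ [4, 18], which covers $\alpha>1/2$. For the whole range $\alpha>0$ there is the following result of Perelman, in which $\langle x\rangle=(1+x^2)^{1/2}$.

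**Theorem 1.1** ([16], as stated in [17]). *Let $V$ be the sum of a periodic function in $L_1(\mathbb T)\cap H^{-1/2}(\mathbb T)$ and a function $V_0$ with $|V_0^{(k)}|\le C\langle x\rangle^{a-k}$ for some $a<1$ and $k=0,1,2$. Then $\mathbb R$ is an essential support of the a.c. spectrum of $H_F$.*

In [17] she showed that the $H^{-1/2}$ condition cannot be dropped. Theorem 1.1 does not exclude embedded eigenvalues or singular continuous spectrum, so it leaves Ao's prediction open for $0<\alpha\le1/2$.

We exclude all singular spectrum for almost every field, and we do so without assuming periodicity. Let
$$V=V_0+V_1+V_2',\qquad V_0\in C^1(\mathbb R),\quad V_0=o(|x|),\quad V_0'\in L_\infty,\tag{1.2}$$
where the three functions are real and
$$\int_{\mathbb R}\Big(\langle x\rangle^{-3/2}V_1^2+\langle x\rangle^{-1/2}V_2^2\Big)dx<\infty.\tag{1.3}$$
Under these conditions (1.1) has a unique self-adjoint realization (Lemma 2.2).

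**Theorem 1.2.** *Assume (1.2) and (1.3). Then for Lebesgue almost every $F>0$ the spectrum of $H_F$ is purely absolutely continuous, is simple, and coincides with $\mathbb R$.*

**Corollary 1.3.** *The conclusion of Theorem 1.2 holds in each of the following cases:*

*(a) $V$ is measurable and $|V|\le C\langle x\rangle^{\gamma}$ with $\gamma<1/4$;*

*(b) $\sup_n\int_n^{n+1}|V|^s\,dx<\infty$ for some $s>1$;*

*(c) $V$ is a periodic distribution in $H^{-1/2}(\mathbb T)$.*

*It also holds for sums of such potentials and a function $V_0$ as in (1.2).*

For $V\in H^{-1}(\mathbb T)$, condition (c) is equivalent to $\sum\gamma_n^2/n<\infty$, where $\gamma_n$ are the gap lengths [10]. Thus Ao's prediction holds for every $\alpha>0$ and almost every $F$.

We also determine the long-time behavior of all states. For $x_0$ large, let
$$T(x)=\int_{x_0}^x\frac{dy}{2\sqrt{Fy-V_0(y)}}$$
be the classical travel time.

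**Theorem 1.4.** *Assume (1.2) and (1.3). For almost every $F>0$ there are a real continuous function $\phi$ on $[x_0,\infty)$ and a unitary operator $\Omega$ in $L_2(\mathbb R)$ such that, for every $\psi\in L_2(\mathbb R)$,*
$$\Big\|e^{-itH_F}\psi-\mathbf 1_{x>x_0}\,e^{i\phi(x)}\,T'(x)^{1/2}\,(\Omega\psi)\big(t-T(x)\big)\Big\|\to0,\qquad t\to+\infty.\tag{1.4}$$
*In particular, $x/t^2\to F$ in probability in every state.*

*Remarks.*

1. A null set of fields has to be excluded. The examples of [6, 15] satisfy (1.3), and by scaling they can be tuned to any given $F$. Theorem 1.2 shows that such examples are always resonances between $V$ and the field. It does not identify the exceptional fields, and it does not decide Ao's prediction at an individual $F$.

2. The weights in (1.3) cannot be multiplied by $\langle x\rangle^{-\epsilon}$. Take $V=\sum g_n\delta(x-n)$ with $g_n$ independent and uniform on $[-1,1]$. Then (1.3) diverges only logarithmically (Appendix 2). Yet for every $F$ except one, the spectrum is almost surely purely singular [12, Theorem 1.2]; see also [8]. By Fubini's theorem, almost every realization has purely singular spectrum for almost every $F$.

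The proof starts from a Liouville transformation, as in [6, 14, 16, 17]. It turns $F$ into the energy of a Schrödinger equation whose potential lies in $H^{-1}$, apart from a slowly varying term. A sum rule of Deift–Killip type [7, 14], applied in the variable $F$, shows that the tail of $V$ beyond a distant point reflects little for most pairs $(F,E)$. This alone cannot give Theorem 1.2, since the spectral measure might concentrate on the exceptional pairs.

The new step is Proposition 4.1, which rules out this concentration. Cut the line at a point and tilt the function $Fx+E$ about that point. The kinetic energy then increases on one side and decreases on the other. Consequently the Weyl function of the left part and the transmission coefficient of the right part are holomorphic in opposite half-planes of the tilt parameter. They are holomorphic in the same half-plane of $E$. These two facts make them almost uncorrelated. The mechanism is that of the bidisc, where real parts of holomorphic functions have Fourier support in two opposite quadrants [19].

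The other tools have known antecedents. The passage from $H^{-1}$ potentials to Dirac systems through a Riccati equation appears in [3]. Formula (2.11) is of Carmona's type [5], and (4.2) is an analogue of Khrushchev's formula [13]. The last step of Section 5 follows an idea of Denisov [9].

## 2. Reduction to a Dirac system

### 2.1. The Liouville transformation

We consider the equation
$$-\psi''+V\psi=(Fx+E)\psi\tag{2.1}$$
for complex $F$ and $E$. Solutions are taken in $H^1_{\rm loc}$. The quasi-derivative $\psi^{[1]}=\psi'-V_2\psi$ is then locally absolutely continuous, and the usual Sturm–Liouville theory applies [11].

For $x\ge1$ put
$$\xi=\tfrac23x^{3/2},\qquad \psi=x^{-1/4}\Psi(\xi),\qquad b(\xi)=1/x.$$
This substitution does not involve $F$ or $E$. It gives $|\psi|^2dx=b|\Psi|^2d\xi$ and
$$-\Psi''+Q\Psi=(F+Eb)\Psi,\qquad Q=\frac Vx-\frac5{36\,\xi^2}.\tag{2.2}$$
The function $b=(3\xi/2)^{-2/3}$ is convex and decreasing. At infinity it is square integrable but not integrable. Primes on functions of $\xi$ denote $\xi$-derivatives.

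**Lemma 2.1.** *There are real $r\in L_2(\mathbb R)$ and $W_1\in H^2(\mathbb R)$ such that on some half-line $\xi>\xi_0$*
$$Q=W+r'+r^2,\qquad W=V_0/x+W_1.$$
*On this half-line $W\in C^1$ and $W'\in L_2$, and $W,W'\to0$ as $\xi\to\infty$.*

The proof is in Appendix 1.

### 2.2. Dirac variables

Fix $A\ge4$ and restrict the parameters to
$$\mathcal D=\{(F,E)\in\mathbb C^2:\ A^{-1}\le\operatorname{Re}F\le A,\ |\operatorname{Im}F|\le A^{-1},\ |E|\le A\}.$$
Below, $X<Y$ are values of $\xi$ exceeding a sufficiently large number that depends on $A$. Constants never depend on $X$, $Y$ or $(F,E)\in\mathcal D$.

For large $\xi$ the function $p=(F+Eb-W)^{1/2}$ satisfies $|p|\asymp1$ and $|\arg p|\le\pi/6$. Put
$$\beta=\operatorname{Im}(F+Eb)=2\operatorname{Re}p\,\operatorname{Im}p.$$
With $\Phi=\Psi'-r\Psi$, equation (2.2) becomes $\Psi'=r\Psi+\Phi$, $\Phi'=-p^2\Psi-r\Phi$. Hence the flux $j=\operatorname{Im}(\overline\Psi\Phi)=\operatorname{Im}(\overline\psi\psi^{[1]})$ satisfies
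$$j'=-\beta|\Psi|^2.\tag{2.3}$$
Define $u,v$ by $\Psi=p^{-1/2}(u+v)$, $\Phi=ip^{1/2}(u-v)$. With $m=\Phi/\Psi$ this reads
$$u=\tfrac12p^{-1/2}(p-im)\Psi,\qquad v=\tfrac12p^{-1/2}(p+im)\Psi.\tag{2.4}$$
Differentiation gives
$$u'=ipu+qv,\qquad v'=-ipv+qu,\qquad q=r+\frac{Eb'-W'}{4p^2}.\tag{2.5}$$
We have
$$\int_X^\infty|q|^2d\xi\le C\varepsilon_X,\qquad \varepsilon_X:=\int_X^\infty(r^2+W'^2+b'^2)\,d\xi\to0.\tag{2.6}$$
The Wronskian of two solutions is
$$\psi_1\psi_2^{[1]}-\psi_1^{[1]}\psi_2=2i(v_1u_2-u_1v_2).\tag{2.7}$$
For real $F,E$ the coefficients $p,q$ are real, $j=|u|^2-|v|^2$ is constant, and real solutions have $v=\bar u$.

### 2.3. Truncated operators

Write $x_X=1/b(X)$ for the point corresponding to $\xi=X$. We say that $(F,E)\in\mathcal D$ is *left admissible* if $\operatorname{Im}(Fx+E)\ge0$ for all $x\le x_X$. It is *right admissible* if the same inequality holds for all $x\ge x_X$.

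We restrict (2.1) to $(-\infty,x_X)$ with the outgoing boundary condition $v(X)=0$. In the original variables this condition is
$$\psi^{[1]}(x_X)=\big(c_X+ix_X^{1/2}p(X)\big)\psi(x_X).$$
Here $c_X$ is the value at $x_X$ of the real function $x^{1/2}r-V_2-1/(4x)$. This function is continuous by Lemma 2.1 and does not depend on $F,E$. The associated form is
$$
\begin{aligned}
\mathfrak h_X[\psi]={}&\int_{-\infty}^{x_X}\Big(|\psi'|^2-2V_2\operatorname{Re}(\overline\psi\psi')+(V_0+V_1-Fx-E)|\psi|^2\Big)dx\\
&-\big(c_X+ix_X^{1/2}p(X)\big)|\psi(x_X)|^2 .
\end{aligned}
$$
It is defined on the space $\mathcal Q_X$ with norm $\|\psi\|_{\mathcal Q}^2=\int_{-\infty}^{x_X}(|\psi'|^2+\langle x\rangle|\psi|^2)\,dx$.

**Lemma 2.2.** *(a) The form $\mathfrak h_X$ defines a Fredholm operator $\mathcal Q_X\to\mathcal Q_X^*$ of index zero, holomorphic in $(F,E)$ near $\mathcal D$.*

*(b) For $F>0$, equation (2.1) is limit point at both ends, and the operators on left half-lines have discrete spectrum. For real $E$ there is a real solution $\varphi\neq0$, unique up to a factor, that is square integrable at $-\infty$. It belongs to $\mathcal Q_X$.*

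The proof is in Appendix 1.

Fix a compactly supported $g\in L_2(\mathbb R)$, and take $X$ so large that $x<x_X/2$ on its support. At a left admissible point,
$$-\operatorname{Im}\mathfrak h_X[\psi]=\int_{-\infty}^{x_X}\operatorname{Im}(Fx+E)|\psi|^2dx+x_X^{1/2}\operatorname{Re}p(X)\,|\psi(x_X)|^2.\tag{2.8}$$
An element of the kernel therefore vanishes at $x_X$. By the boundary condition so does its quasi-derivative, and the element is zero. Thus $\mathfrak h_X$ is invertible. Put
$$\psi_X=\mathfrak h_X^{-1}g,\qquad M_X(F,E)=\int\bar g\,\psi_X\,dx.$$
The function $M_X$ is holomorphic near every left admissible point. Since $\mathfrak h_X[\psi_X]=\overline{M_X}$, (2.8) and the Cauchy–Schwarz inequality give
$$|M_X|\le\|g\|^2\Big/\inf_{\operatorname{supp}g}\operatorname{Im}(Fx+E).\tag{2.9}$$

We shall repeatedly move integrals off the real axis. For $\chi\in C_0^\infty(\mathbb R)$ let
$$\tilde\chi(t)=\big(\chi(\operatorname{Re}t)+i\operatorname{Im}t\,\chi'(\operatorname{Re}t)\big)\,\vartheta(\operatorname{Im}t),$$
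where $\vartheta\in C_0^\infty(-1/A,1/A)$ equals $1$ near zero. Suppose $h$ is holomorphic in a rectangle of height $1/A$ above the support of $\chi$, and continuous up to the real axis. Stokes' formula gives
$$\int_{\mathbb R}\chi h\,dt=2i\iint_{\operatorname{Im}t>0}\bar\partial\tilde\chi\;h\;d^2t,\qquad|\bar\partial\tilde\chi|\le C\|\chi\|_{C^2}\operatorname{Im}t.\tag{2.10}$$

For real $F,E$ set $w_X=\operatorname{Im}M_X\ge0$ and $\hat g(E)=\int g\varphi\,dx$. Let $\mu_F$ be the spectral measure of $g$ for $H_F$.

**Lemma 2.3.** *For real $F,E$,*
$$w_X=\frac{|\hat g|^2}{4|u_\varphi(X)|^2}.\tag{2.11}$$
*For real $\chi\in C_0^\infty(-A/2,A/2)$,*
$$\Big|\int\chi w_X\,dE\Big|\le C\|\chi\|_{C^2},\qquad \lim_{X\to\infty}\int\chi w_X\,dE=\pi\int\chi\,d\mu_F.\tag{2.12}$$

*Proof.* By (2.8), $w_X=|u_{\psi_X}(X)|^2$. Test the equation for $\psi_X$ against $\varphi$ and use (2.7). This gives $\hat g=-2i\,v_\varphi(X)u_{\psi_X}(X)$, and (2.11) follows.

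For real $F$ and $\operatorname{Im}E>0$, (2.8) gives $\|\psi_X\|\le\|g\|/\operatorname{Im}E$. Any weak limit of $\psi_X$ as $X\to\infty$ is an $L_2(\mathbb R)$ solution of the inhomogeneous equation. By Lemma 2.2(b) it equals $(H_F-E)^{-1}g$. Hence $M_X$ converges to the Borel transform of $\mu_F$. Now (2.12) follows from (2.9), (2.10), dominated convergence and Stieltjes inversion. ∎

## 3. Analysis of the transmission coefficient

### 3.1. Bounds for complex parameters

Let $(F,E)$ be right admissible, so that $\beta\ge0$ on $[X,\infty)$ and $\operatorname{Im}F\ge0$. Let $(u,v)$ solve (2.5) with $u(Y)=1$, $v(Y)=0$.

We have $j(Y)>0$, so (2.3) gives $\operatorname{Im}m>0$ on $[X,Y]$. By (2.4), $u$ does not vanish there, and $f=v/u$ satisfies
$$|f|=\Big|\frac{2p}{p-im}-1\Big|\le1+\frac{2|p|}{\operatorname{Re}p}\le4.\tag{3.1}$$
The reflection and transmission coefficients of the interval $[X,Y]$ are
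$$f_{X,Y}=f(X),\qquad \tau_{X,Y}=\frac1{u(X)}\exp\Big(-i\int_X^Yp\,d\xi\Big)=\exp\Big(\int_X^Yqf\,d\xi\Big).\tag{3.2}$$
Both are holomorphic near every right admissible point. Conservation of the flux gives
$$|\tau_{X,Y}|^2=1-|f_{X,Y}|^2\qquad\text{for real }F,E.\tag{3.3}$$
By (2.7), every solution $(u_1,v_1)$ of (2.5) satisfies
$$v_1(Y)\,\tau_{X,Y}\exp\Big(i\int_X^Yp\,d\xi\Big)=v_1(X)-f_{X,Y}\,u_1(X).\tag{3.4}$$

**Lemma 3.1.** *At right admissible points:*

*(a) $|\tau_{X,Y}|\le C$;*

*(b) if $\operatorname{Im}E\ge0$, then $|\tau_{X,Y}|\le1+o(1)$ as $X\to\infty$, uniformly in $Y,F,E$;*

*(c) if $E$ is real and $\operatorname{Im}F>0$, then $|1-\tau_{X,Y}|\le C\varepsilon_X/\operatorname{Im}F$.*

*Proof.* From (2.5),
$$|\operatorname{Im}q|\le C\big(|b'\operatorname{Im}E|+(|W'|+|b'|)\beta\big).$$
If $\operatorname{Im}E\ge0$, then $\beta\ge b\operatorname{Im}E$, and so $|b'\operatorname{Im}E|\le\beta/\xi$. If $\operatorname{Im}E<0$, convexity of $b$ gives
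$$\beta(\xi)\ge\beta(\xi)-\beta(X)\ge(\xi-X)\,|b'(\xi)\operatorname{Im}E|.$$
Hence $|\operatorname{Im}q|\le\delta\operatorname{Im}p$, where
$$\delta(\xi)=\begin{cases}C\big(|W'|+\xi^{-1}\big),&\operatorname{Im}E\ge0,\\ C\big(|W'|+(\xi-X)^{-1}\big),&\operatorname{Im}E<0.\end{cases}$$
Take $L=0$ in the first case and a large constant $L$ in the second. Then $\delta\le1/2$ on $[X+L,\infty)$. The integral $\int_{X+L}^\infty\delta^2\,d\xi$ is bounded, and in the first case it tends to zero as $X\to\infty$.

For any solution of (2.5), the quantity $J=|u|^2-|v|^2$ satisfies
$$J'=-2\operatorname{Im}p\,(|u|^2+|v|^2)-4\operatorname{Im}q\,\operatorname{Im}(v\bar u).\tag{3.5}$$
Since $4\delta|u||v|\le2|v|^2+2\delta^2(J+|v|^2)$, we obtain $J'\le-2(1-\delta^2)\operatorname{Im}p\;J$ on $[X+L,Y]$. Integrating backwards from $J(Y)=1$ gives
$$|u(X+L)|^2\ge J(X+L)\ge\exp\Big(2\int_{X+L}^Y(1-\delta^2)\operatorname{Im}p\,d\xi\Big).$$
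Thus $|\tau_{X+L,Y}|\le\exp(C\int_{X+L}^\infty\delta^2\,d\xi)$. By (2.6) and (3.1), the part of the integral $\int qf$ in (3.2) that lies in $[X,X+L]$ is bounded. This also covers the case $Y\le X+L$, and proves (a) and (b).

For (c), we have $f'=-2ipf+q(1-f^2)$, $f(Y)=0$ and $\operatorname{Im}p\ge c\operatorname{Im}F$. By (3.1),
$$|f(\xi)|\le17\int_\xi^Ye^{-2c(\xi'-\xi)\operatorname{Im}F}\,|q(\xi')|\,d\xi'.$$
Young's inequality gives $\int_X^Y|qf|\,d\xi\le C\varepsilon_X/\operatorname{Im}F$. Together with (3.2) and (a), this proves (c). ∎

### 3.2. Smallness in the mean over the field

Put $h=1-\tau_{X,Y}$, $I=[2/A,A/2]$ and $\mathbb D_+=\{t:|t|\le A,\ \operatorname{Im}t\ge0\}$. For $s\in I$ and $t\in\mathbb D_+$ define
$$h_0(s,t)=h(s,t),\qquad h_1(s,t)=\overline{h\big(s-\bar t\,b(X),\ \bar t\,\big)}.$$
The arguments of $h$ are right admissible in both cases. In the second case $\beta(\xi)=(b(X)-b(\xi))\operatorname{Im}t$. So $h_0$ and $h_1$ are holomorphic in $t$, and they are bounded by Lemma 3.1(a).

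**Lemma 3.2.** *There is $\sigma>0$ such that, for $k=0,1$ and $t\in\mathbb D_+$ with $|t|\le A/2$,*
$$\|h_k(\cdot,t)\|_{L_2(I)}\le C\varepsilon_X^{\sigma}.$$

*Proof.* Let $E\in[-A,A]$. Choose $\chi\in C_0^\infty(1/A,A)$ with $\chi\ge0$ and $\chi=1$ near $I$. Apply (2.10) in the variable $F$ and use Lemma 3.1(c). This gives $|\int\chi h\,dF|\le C\varepsilon_X$. For real parameters $|\tau_{X,Y}|\le1$, so $|h|^2\le2\operatorname{Re}h$. Hence
$$\int\chi(F)\,|h(F,E)|^2\,dF\le C\varepsilon_X.$$
It follows that $\|h_k(\cdot,t)\|_{L_2(I)}\le C\varepsilon_X^{1/2}$ on the diameter of $\mathbb D_+$.

The function $\log\|h_k(\cdot,t)\|_{L_2(I)}$ is subharmonic and bounded above in $\mathbb D_+$. The harmonic measure of the diameter is bounded below for $|t|\le A/2$. The two-constants theorem completes the proof. ∎

## 4. End of the proof of Theorem 1.2

### 4.1. Decorrelation of the two sides of the cut

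Lemma 3.2 shows that $f_{X,Y}$ is small with respect to Lebesgue measure. We now show that it is also small with respect to the measure $w_X\,dF\,dE$, for which we have no pointwise bound.

**Proposition 4.1.** *Let $\chi\ge0$ be smooth and supported in $[3/A,A/3]\times[-A/3,A/3]$. Then, uniformly in $Y>X$,*
$$\iint\chi\;w_X\,|f_{X,Y}|^2\,dF\,dE\le C\varepsilon_X^\sigma.$$

*Proof.* By (3.3), $|f_{X,Y}|^2\le2(1-|\tau_{X,Y}|)\le2\operatorname{Re}h$. Therefore
$$w_X|f_{X,Y}|^2\le2\operatorname{Im}M_X\,\operatorname{Re}h=\operatorname{Im}(M_Xh)+\operatorname{Im}(M_X\bar h).\tag{4.1}$$
We integrate the two terms along different families of lines.

For the first term take $(F,E)=(s,t)$. For real $s$ and $t\in\mathbb D_+$ this point is left admissible. The product $M_X(s,t)h_0(s,t)$ is holomorphic in $t$, and $|M_X|\le\|g\|^2/\operatorname{Im}t$ by (2.9).

For the second term take
$$(F,E)=\big(s-t\,b(X),\ t\big).$$
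This change of variables has Jacobian $1$. For real $s$ and $t\in\mathbb D_+$,
$$\operatorname{Im}(Fx+E)=(1-x/x_X)\operatorname{Im}t.$$
So the point is again left admissible, and $|M_X|\le2\|g\|^2/\operatorname{Im}t$. For real $t$ we have $\bar h(F,E)=h_1(s,t)$. Thus $M_X\bar h$ extends holomorphically in $t$ as $M_Xh_1$.

In both cases $\chi$, as a function of $t$, vanishes unless $s\in I$, is supported in $|t|\le A/3$, and has bounded $C^2$ norm. Apply (2.10) in $t$. The factor $\operatorname{Im}t$ cancels the bound for $M_X$. After integrating in $s$ we obtain
$$\Big|\iint\chi M_Xh\,dF\,dE\Big|+\Big|\iint\chi M_X\bar h\,dF\,dE\Big|\le C\max_{k=0,1}\ \sup_{t\in\mathbb D_+,\,|t|\le A/2}\|h_k(\cdot,t)\|_{L_2(I)}.$$
The claim follows from Lemma 3.2 and (4.1). ∎

### 4.2. Absence of singular spectrum

Let $F,E$ be real. Apply (3.4) to $\varphi$ and use (2.11) and (3.3). With $B=u_\varphi(X)/v_\varphi(X)$, so that $|B|=1$, we get
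$$w_Y=w_X\,\frac{1-|f_{X,Y}|^2}{|1-Bf_{X,Y}|^2}\ \ge\ w_X\big(1-2|f_{X,Y}|\big).\tag{4.2}$$
By the Cauchy–Schwarz inequality, (2.12) and Proposition 4.1,
$$\iint\chi\,(w_X-w_Y)_+\,dF\,dE\le2\iint\chi\,w_X|f_{X,Y}|\,dF\,dE\le C\varepsilon_X^{\sigma/2}.$$
By (2.12) and dominated convergence, $\iint\chi\,(w_Y-w_X)\,dF\,dE\to0$ as $X,Y\to\infty$. Since
$$|w_X-w_Y|=2(w_X-w_Y)_++(w_Y-w_X)$$
and $A$ is arbitrary, $w_X$ converges in $L_{1,\rm loc}\big((0,\infty)\times\mathbb R\big)$ to some function $w$.

Along a suitable sequence $X_n\to\infty$, we then have $w_{X_n}(F,\cdot)\to w(F,\cdot)$ in $L_{1,\rm loc}(\mathbb R)$ for almost every $F$. For these $F$, (2.12) gives
$$d\mu_F=\pi^{-1}w(F,E)\,dE.$$
Let $g$ run through a countable dense set of compactly supported functions. We conclude that $H_F$ has purely a.c. spectrum for almost every $F$.

The remaining assertions of Theorem 1.2 are proved in Section 5.2. Corollary 1.3 is deduced in Appendix 2.

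## 5. Proof of Theorem 1.4

We regard $T$ also as a function of $\xi$, so that $dT/d\xi\asymp b$. For real $F$ and bounded $E$,
$$p(\xi,E)=p(\xi,0)+E\,\frac{dT}{d\xi}+O\big(b^2+b|W_1|\big).\tag{5.1}$$
Here $p(\xi,0)$ is real and the remainder is integrable.

### 5.1. Asymptotics of the solutions

Apply Lemma 3.2 at $t=i$ and Fatou's lemma. They show that the set of $F\in I$ for which $\tau_{X,Y}(F,i)\to0$ as $Y\to\infty$ has measure at most $C\varepsilon_X^{2\sigma}$. So for almost every $F>0$ there are arbitrarily large $X_0$ with
$$\limsup_{Y\to\infty}|\tau_{X_0,Y}(F,i)|>0.\tag{5.2}$$
Fix such an $F$, for which the spectrum is also purely a.c., and a large $X_0$ satisfying (5.2). Take $x_0=x_{X_0}$; another choice of $x_0$ only translates $\Omega\psi$.

Let $(u^0,v^0)$ solve (2.5) at $E=i$ with $u^0(X_0)=0$, $v^0(X_0)=1$. Put $K=|v^0|^2-|u^0|^2$. By (3.5) and $\delta\le1/2$,
$$\operatorname{Im}p\,\big(|u^0|^2-2\delta^2K\big)\le K'-2\operatorname{Im}p\;K\le\operatorname{Im}p\,\big(7|u^0|^2+2\delta^2K\big).\tag{5.3}$$
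In particular $K>0$. Set
$$\ell(\xi)=\log K(\xi)-2\int_{X_0}^\xi\operatorname{Im}p\,d\xi'.$$
By (3.4), $\ell(Y)\le-2\log|\tau_{X_0,Y}(F,i)|$. So (5.2) gives $\liminf_{\xi\to\infty}\ell(\xi)<\infty$. Since $\delta^2$ is integrable, the first inequality in (5.3) yields
$$\int^\infty\operatorname{Im}p\,\frac{|u^0|^2}{K}\,d\xi<\infty.$$
Both inequalities together then show that $\ell$ has a finite limit.

As $\operatorname{Im}p\asymp dT/d\xi$, we also have $\int^\infty|u^0/v^0|^2\,dT<\infty$. Hence there is a set $\mathcal G\subset[X_0,\infty)$, whose complement has finite $dT$-measure, along which $u^0/v^0\to0$.

Put
$$\phi=-\arg v^0,\qquad \Theta(\xi,E)=\phi(\xi)+E\,T(\xi).$$
By (5.1) and the convergence of $\ell$, there is $c_0>0$ such that along $\mathcal G$
$$v^0e^{i\Theta(\xi,i)}\to c_0,\qquad u^0e^{i\Theta(\xi,i)}\to0.\tag{5.4}$$

**Lemma 5.1.** *For real $E$ let $a_\xi(E)=u_\varphi(\xi,E)\,e^{-i\Theta(\xi,E)}$, with $\varphi$ normalized measurably in $E$. As $\xi\to\infty$ in $\mathcal G$, $a_\xi$ converges locally in measure to a function $a$ with $0<|a|<\infty$ almost everywhere.*

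*Proof.* Take $A$ arbitrarily large and define
$$\tilde\tau(E)=\tau_{X,Y}(F,E)\exp\Big(i\int_X^Yp\,d\xi-i\Theta(Y,E)+i\Theta(X,E)\Big).$$
Then (3.4) reads
$$v_1(Y)\,e^{i\Theta(Y,E)}\,\tilde\tau=\big(v_1(X)-f_{X,Y}u_1(X)\big)\,e^{i\Theta(X,E)}.\tag{5.5}$$
Let $X<Y$ tend to infinity in $\mathcal G$. Applying (5.5) to $(u^0,v^0)$ and using (3.1) and (5.4), we find $\tilde\tau(i)\to1$.

By Lemma 3.1(b) and (5.1), $|\tilde\tau|\le1+o(1)$ on $\mathbb D_+$. Thus $1+o(1)-\operatorname{Re}\tilde\tau$ is a nonnegative harmonic function whose value at $i$ tends to zero. Its integral over $[-A/2,A/2]$ therefore tends to zero. Hence $\tilde\tau\to1$ in measure on this interval, and $f_{X,Y}\to0$ in measure by (3.3).

Now apply (5.5) to $\varphi$. It shows that $a_Y/a_X\to1$ locally in measure. So $a_\xi$ is Cauchy in measure with values in the group $\mathbb C\setminus\{0\}$, which proves the lemma. ∎

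### 5.2. The eigenfunction expansion

By Lemma 2.2(b), the expansion theorem of [11, Sections 8 and 9] applies. It states that $\varphi(x,E)$ can be chosen real entire in $E$, and that $g\mapsto\hat g$ extends to a unitary map onto $L_2(\mathbb R,d\rho)$, for some measure $\rho$. This map takes $H_F$ to multiplication by $E$, and it takes the Green function $G(x,\cdot\,;i)$ to $\varphi(x,E)/(E-i)$.

For our $F$ we have $d\rho=\rho(E)\,dE$. Lemmas 2.3 and 5.1 and Fatou's lemma give
$$4\pi|a|^2\rho\ge1\qquad\text{almost everywhere.}\tag{5.6}$$
So $\rho>0$ almost everywhere, and the spectrum is simple and equals $\mathbb R$. This completes the proof of Theorem 1.2.

We next show that for large $\xi\in\mathcal G$
$$\int\frac{\varphi(x,E)^2}{1+E^2}\,d\rho=\operatorname{Im}G(x,x;i)\le Cx^{-1/2}.\tag{5.7}$$
Let the indices $\pm$ denote the solutions at $E=i$ that are square integrable at $\pm\infty$. Then $\operatorname{Im}m_+>0>\operatorname{Im}m_-$, and
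$$|G(x,x;i)|=\frac{x^{-1/2}}{|m_+-m_-|}\le\frac{x^{-1/2}}{|\operatorname{Im}m_-|}.$$
By (2.4), $|v_-|^2\ge|j_-|/2$. By (2.3), $|j_-|$ increases. So $|v_-|$ is bounded below. By (2.7),
$$\frac{u_-}{v_-}-\frac{u^0}{v^0}=\frac{\rm const}{v_-v^0},$$
and $|v^0|\to\infty$ along $\mathcal G$ by (5.4). Hence $u_-/v_-\to0$ along $\mathcal G$, that is, $m_-\to-i\sqrt F$. This proves (5.7).

Suppose now that $\hat\psi$ is bounded and supported in a bounded set $S$ on which $a$ and $\rho$ are bounded. Such $\psi$ are dense in $L_2(\mathbb R)$. In what follows $T'=dT/dx$. We have
$$\varphi=2x^{-1/4}p^{-1/2}\operatorname{Re}\big(a_\xi e^{i\Theta}\big),\qquad x^{-1/2}p^{-1}=2T'(x)\,(1+o(1)).$$
By Lemma 5.1, the difference
$$(2T')^{-1/2}\varphi-2\operatorname{Re}\big(ae^{i\Theta}\big)$$
tends to zero in measure on $S$ as $\xi\to\infty$ in $\mathcal G$. By (5.7) it is bounded in $L_2(S,d\rho)$. So it tends to zero in $L_1(S,d\rho)$.

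Insert this into $(e^{-itH_F}\psi)(x)=\int e^{-iEt}\,\hat\psi\,\varphi\,d\rho$. The term containing $\bar a\,e^{-iE(t+T)}$ tends to zero by the Riemann–Lebesgue lemma. Thus, uniformly in $t\ge0$,
$$T'(x)^{-1/2}\big(e^{-itH_F}\psi\big)(x)=e^{i\phi}\,(\Omega\psi)(t-T)+o(1),\qquad\xi\to\infty\text{ in }\mathcal G,\tag{5.8}$$
where
$$(\Omega\psi)(s)=\sqrt2\int e^{-iEs}\,\hat\psi(E)\,a(E)\,\rho(E)\,dE.$$
Plancherel's theorem and (5.6) give
$$\|\Omega\psi\|^2=4\pi\int|\hat\psi|^2|a|^2\rho^2\,dE\ge\|\psi\|^2.\tag{5.9}$$

Fix $N$ and consider the set $\Sigma_t=\{x:\ \xi\in\mathcal G,\ |T(x)-t|\le N\}$. By (5.8), the difference in (1.4) tends to zero in $L_2(\Sigma_t)$. The complement of $\mathcal G$ has finite $dT$-measure. So the squared norm on $\Sigma_t$ of each of the two terms in (1.4) tends to $\int_{-N}^N|\Omega\psi|^2ds$.

Since $e^{-itH_F}$ is unitary, this integral is at most $\|\psi\|^2$. Letting $N\to\infty$, we obtain equality in (5.9). It follows that, as $t\to\infty$, both terms have limiting squared norm at most $\int_{|s|>N}|\Omega\psi|^2ds$ outside $\Sigma_t$. This proves (1.4) for a dense set of $\psi$.

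Equality in (5.9) means that $4\pi|a|^2\rho=1$ almost everywhere. Hence $\Omega$ extends to a unitary operator, and (1.4) extends to all $\psi$. The last assertion of the theorem follows from $T(x)\sim\sqrt{x/F}$. ∎

## Appendix 1

*Proof of Lemma 2.1.* We have
$$\frac1x\frac{dV_2}{dx}=\frac d{d\xi}\big(x^{-1/2}V_2\big)+\frac{V_2}{2x^2}.$$
So (1.3) gives $Q-V_0/x=g_1+g_2'$, with real $g_1,g_2$ square integrable in $\xi$ at infinity. Replace $g_1,g_2$ by zero for $\xi\le\xi_0$. This produces a real $\tilde Q\in H^{-1}(\mathbb R)$ whose norm is as small as we wish when $\xi_0$ is large.

Let $\mathcal K=(1-\partial_\xi^2)^{-1}$. The symbol $i\zeta+(1+\zeta^2)^{-1}$ of $\partial_\xi+\mathcal K$ has modulus comparable to $\langle\zeta\rangle$. So this operator is an isomorphism $L_2\to H^{-1}$, and it preserves real-valuedness. Since $L_1\subset H^{-1}$, the map
$$r\mapsto(\partial_\xi+\mathcal K)^{-1}\big(\tilde Q-r^2\big)$$
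is a contraction of a small ball in real $L_2$. Its fixed point satisfies $\tilde Q=\mathcal Kr+r'+r^2$.

Take $W_1=\mathcal Kr\in H^2$. Finally, $V_0/x\to0$ and $\partial_\xi(V_0/x)=O(1/\xi)$ by (1.2). ∎

*Proof of Lemma 2.2.* Sobolev's inequality on intervals of length $\langle x\rangle^{-1/2}$ gives
$$\sup\langle x\rangle^{1/4}|\psi|\le C\|\psi\|_{\mathcal Q}.$$
Hence the terms of $\mathfrak h_X$ containing $V_1$ and $V_2$ are bounded forms, with norms at most
$$C\|\langle x\rangle^{-3/4}V_1\|_{L_2}\quad\text{and}\quad C\|\langle x\rangle^{-1/4}V_2\|_{L_2}.$$
They are compact when $V_1,V_2$ are test functions, and therefore in general. The terms containing $V_0$ and $E$, and the boundary term, are also compact. Thus $\mathfrak h_X$ is a compact perturbation of the coercive form $\int\big(|\psi'|^2+(F|x|+1)|\psi|^2\big)dx$. This proves (a).

Let $F>0$ and $E$ be real. The same bounds show that $\mathfrak h_X$ is coercive on functions supported in $(-\infty,-R]$, for large $R$. So there is exactly one solution in $\mathcal Q_X$ with a given value at $-R$.

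Let $\psi$ be any solution that is square integrable at $-\infty$. For real Lipschitz $\theta$ with compact support in $(-\infty,-R]$,
$$\mathfrak h_X[\theta\psi]=\int\theta'^2|\psi|^2dx.$$
By coercivity, $\psi\in\mathcal Q_X$. This gives the assertions about $\varphi$ and the limit point property at $-\infty$. Discreteness follows from the compact embedding $\mathcal Q_X\subset L_2$.

At $+\infty$ take a solution with $j=1$, so that $|u|\ge1$. We have $p\to\sqrt F$ and $\int_n^{n+1}|q|\,d\xi\to0$. So (2.5) gives
$$\int_n^{n+1}|\Psi|^2d\xi\ge c\big(|u(n)|^2+|v(n)|^2\big)\ge c$$
for large $n$. Since $b$ is not integrable, $\int b|\Psi|^2d\xi=\infty$. The equation is therefore limit point at $+\infty$. ∎

## Appendix 2

Here we prove Corollary 1.3. The class defined by (1.2) and (1.3) is linear, so it suffices to treat the three cases separately. In case (a) take $V_1=V$.

For the other cases, let $\theta_k$, $k\ge0$, be a smooth partition of unity with $\theta_k$ supported where $\langle x\rangle\asymp4^k$ and with uniformly bounded derivatives. Take a real $\omega\in C_0^\infty$ with $\int\omega=1$, and put $\omega_k(x)=2^k\omega(2^kx)$. Let $\kappa_k$ be the compactly supported primitive of the Dirac mass at $0$ minus $\omega_k$. Then $V=\omega_k*V+(\kappa_k*V)'$ for each $k$. Hence $V=V_1+V_2'$ with
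$$V_1=\sum_k\big(\theta_k\,(\omega_k*V)-\theta_k'\,(\kappa_k*V)\big),\qquad V_2=\sum_k\theta_k\,(\kappa_k*V).$$
Let $\|\cdot\|_*$ denote the supremum of the $L_2$ norms over unit intervals. The integral (1.3) is at most
$$C\sum_k\Big(2^{-k}\|\omega_k*V\|_*^2+2^k\|\kappa_k*V\|_*^2\Big).\tag{A2.1}$$

In case (b) we may assume $s\le2$. By Young's inequality, the $k$-th term of (A2.1) is $O(2^{-k(2-2/s)})$, so the series converges. For a $\delta$-comb with bounded couplings the same estimate, with $s=1$, gives $O(1)$ for each term. This is the logarithmic divergence used in Remark 2.

In case (c), the Fourier transforms of $\omega_k$ and $2^k\kappa_k$ at the frequency $2\pi n$ are $O\big(\min(1,2^k/|n|)\big)$. By Parseval's identity, (A2.1) is at most
$$C\sum_n|\hat V(n)|^2\sum_k2^{-k}\min\big(1,4^k/n^2\big)\le C\sum_n\frac{|\hat V(n)|^2}{\langle n\rangle}<\infty,$$
where $\hat V(n)$ are the Fourier coefficients of $V$. ∎
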